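\documentclass[fleqn]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rmk}[dfn]{Remark}

\theoremstyle{plain}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{thm}[dfn]{Theorem}

\def \N{\mathbb{N}}
\def \Z{\mathbb{Z}}
\def \F{\mathbb{F}}
\def \cR{\mathcal{R}}
\def \cS{\mathcal{S}}
\def \cF{\mathcal{F}}
\def \cH{\mathcal{H}}
\def \cQ{\mathcal{Q}}
\def \sP{\mathsf{P}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\title{On the Haagerup property of von Neumann algebras of equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an ergodic probability measure preserving equivalence relation $\cR$ which does not have the Haagerup property,
although the $\mathrm{II}_1$ factor $L(\cR)$ has it.
This gives a negative answer to a question going back to Popa.
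For the construction, we study crossed products of Markov fields over free groups.
We also prove that the answer becomes positive, for every twist,
if the approximating maps are required to be compact on $L^1$ instead of $L^2$.
\end{abstract}

\maketitle

\section{Introduction}
By the theorem of Feldman and Moore (\cite{FM}), a separable $\mathrm{II}_1$ factor with a Cartan subalgebra has the form $L(\cR,\sigma)$,
where $\cR$ is a probability measure preserving equivalence relation and $\sigma$ is a $2$-cocycle.
One factor can have several such descriptions, so it is a basic problem to decide which properties of $\cR$ are remembered by the algebra alone.
Approximation properties are the first candidates, in view of the following facts (see \cite{CFW}, \cite{Ch}).

\begin{thm}\label{classical}
Let $\Gamma$ be a countable group and $\cR$ a probability measure preserving countable equivalence relation.
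\begin{itemize}
\item[{\rm (i)}] $\cR$ is amenable if and only if $L(\cR,\sigma)$ is injective for one, or equivalently for every, $2$-cocycle $\sigma$.
\item[{\rm (ii)}] $\Gamma$ has the Haagerup property if and only if $L(\Gamma)$ has it.
\item[{\rm (iii)}] If $\cR$ is generated by a free action of $\Gamma$ and $L(\cR)$ has the Haagerup property, then $\cR$ has it.
\end{itemize}
\end{thm}

The assertion (iii) follows from (ii), because $L(\Gamma)\subset L(\cR)$.
Its converse fails for the action of $SL_2(\Z)$ on the torus.
Jolissaint (\cite{J2}) showed that the Haagerup property of $\cR$ amounts to the Haagerup property of $L(\cR)$ relative to its Cartan subalgebra.
Whether (iii) holds for every $\cR$ is a question going back to Popa (\cite[Section 3.5]{Po}); see also \cite{AD}, \cite{U}.
As far as we know, it has remained open.

We show here that the answer is negative (Theorem \ref{main}).
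Our factor has the Haagerup property and two Cartan subalgebras, both untwisted.
One of the two relations has the Haagerup property, while the other has a subrelation with infinite classes and relative property (T).
In particular, the Haagerup property of $\cR$ is not an invariant of $L(\cR)$.

Our results are related to the work of Takeishi (\cite{T}),
who proved that an \'etale groupoid is amenable if and only if the reduced $C^*$-algebra of some Fell line bundle over it is nuclear.
He turns positive definite functions on the groupoid into completely positive multipliers of a bundle (\cite[Lemma 4.2]{T}).
Conversely, he recovers positive definite functions by taking fiberwise norms of the vector representing a completely positive map (\cite[Theorem 5.4]{T}).
The first idea has a parallel in the compact maps on our factor, which can be described by a multiplier on a percolation groupoid combined with fiberwise conditional expectations.
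The second one shows that the answer is positive when the maps are compact on $L^1$ (Theorem \ref{positive}).

Three further ingredients are borrowed.
The use of walls in a tree to deform a shift comes from the work of Cornulier, Stalder and Valette on wreath products (\cite{CSV}).
The estimate for relative property (T) is the spectral measure argument of Burger and Shalom (\cite{Bu}, \cite{Sh}).
Producing a second Cartan subalgebra by a Fourier transform follows Ozawa and Popa (\cite{OP}).
The new step is to perturb a rigid algebraic action by independent random automorphisms, one on each half-edge of a tree.
The perturbation is small enough to keep the rigidity of the relation, and large enough to destroy that of the algebra.

\section{Preliminaries}

In what follows, a {\it relation} is a countable Borel equivalence relation preserving a probability measure on a standard Borel space.
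Null sets are ignored.
Von Neumann algebras come with a faithful normal tracial state $\tau$, unless stated otherwise, and inclusions and expectations preserve it.
Inner products are linear in the first variable. We write $\F=\Z/2\Z$ and $\N=\{0,1,2,\dots\}$.

\subsection{Equivalence relations}
Let $\cR$ be a relation on $(Y,\mu)$, with full group $[\cR]$.
Integrating the counting measures of the classes gives a measure $\mu_{\cR}$ on $\cR$.
The algebra $L(\cR,\sigma)$ is generated by $L^\infty(Y)$ and unitaries $u_\varphi$, $\varphi\in[\cR]$,
with $u_\varphi fu_\varphi^*=f\circ\varphi^{-1}$. We omit $\sigma$ when it is trivial.

\begin{dfn}(cf.~\cite{J2}, \cite{AD})
A Borel function $\psi$ on $\cR$ is {\it positive definite} if its restriction to almost every class is a positive definite kernel with $1$ on the diagonal.
The relation $\cR$ has the {\it Haagerup property} if there are positive definite functions $\psi_n$ converging to $1$ almost everywhere such that
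$\mu_{\cR}(\{|\psi_n|>\varepsilon\})<\infty$ for all $n$ and all $\varepsilon>0$.
\end{dfn}

The GNS construction writes a positive definite function as $\psi(y,y')=\langle\pi(y,y')\xi_{y'},\xi_y\rangle$,
where $\pi$ is a unitary representation of $\cR$ on a measurable field of Hilbert spaces and $\xi$ is a unit section.
The direct integral of the field carries a normal representation of $L^\infty(Y)$ and the unitary representation
$(\pi(\varphi)\eta)_y=\pi(y,\varphi^{-1}y)\eta_{\varphi^{-1}y}$ of $[\cR]$.
The operator $1_B\pi(\varphi)$ depends only on the restriction of $\varphi^{-1}$ to $B$, and
\begin{equation}\label{gns}
\|\pi(\varphi)\xi-\xi\|^2=2\int_Y\bigl(1-\re\psi(y,\varphi^{-1}y)\bigr)\,d\mu(y).
\end{equation}

\subsection{Von Neumann algebras}
\begin{dfn}(cf.~\cite{Ch}, \cite{J1})
A von Neumann algebra $M$ has the {\it Haagerup property} if there is a net of normal completely positive maps $\phi_i:M\to M$,
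with $\phi_i(1)\leq1$ and $\tau\circ\phi_i\leq\tau$, which are compact on $L^2(M)$ and satisfy $\|\phi_i(a)-a\|_2\to0$ for all $a\in M$.
\end{dfn}

\begin{lem}\label{perm}
The Haagerup property passes to subalgebras, to weak closures of increasing unions,
and to crossed products by trace preserving actions of finite groups.
\end{lem}
\begin{proof}
For the first two assertions, compose the maps with conditional expectations.
For the third, use the trace preserving inclusion $M\rtimes D\subset M\otimes B(\ell^2(D))$.
\end{proof}

\section{Markov Fields over Free Groups}

Let $\Gamma$ be the free group on a finite set $\{s_j\}_{j\in J}$.
Its Cayley tree has vertex set $\Gamma$ and edge set $\Gamma\times J$, where $e=(g,j)$ goes from $o(e)=g$ to $t(e)=gs_j^{-1}$.
The group acts on the tree from the left.
A subtree is {\it rooted} if it contains the vertex $1$.
We write $|T|$ for the number of edges of $T$, and $[1,g]$ for the geodesic from $1$ to $g$.

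\subsection{The case of countably many states}
Let $\Gamma$ act on a probability space $Z$, preserving the measure.
Suppose that for each vertex and each edge $a$ we are given a measurable map $\ell_a$ from $Z$ to a countable set,
called the {\it label} of $a$, with $\ell_{ga}(gz)=\ell_a(z)$.
For a subtree $C$, let $\cF_C$ be the $\sigma$-algebra generated by the labels of its vertices and edges, and let $E_C$ be the conditional expectation onto $\cF_C$.

\begin{dfn}\label{markov}
The labels form a {\it locally finite Markov field} if the following hold:
\begin{itemize}
\item[{\rm (i)}] They generate the $\sigma$-algebra of $Z$.
\item[{\rm (ii)}] $E_TE_{T'}=E_{T\cap T'}$ for all finite rooted subtrees $T,T'$.
\item[{\rm (iii)}] For each finite rooted subtree $T$, every level set of $\ell_1$ is a finite union of atoms of $\cF_T$.
\end{itemize}
\end{dfn}

\begin{prop}\label{countable}
If $Z$ carries a locally finite Markov field, then $M=L^\infty(Z)\rtimes\Gamma$ has the Haagerup property.
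\end{prop}
\begin{proof}
For a finite rooted subtree $T$, define a projection on $L^2(Z)$ by
\begin{equation*}
Q_T=E_T-\bigvee_{T'\subsetneq T}E_{T'},
\end{equation*}
where $T'$ runs over rooted subtrees.
If $T\not\subset T'$, then $Q_TE_{T'}=Q_TE_{T\cap T'}=0$ by (ii).
Hence the $Q_T$ are mutually orthogonal, and induction on $|T|$ gives $E_T=\sum_{T'\subset T}Q_{T'}$.
By martingale convergence, $E_C=\sum_{T\subset C}Q_T$ for every rooted subtree $C$, finite or not.
In particular $\sum_TQ_T=1$ by (i).

Fix $0<r<1$. Let $\Pi$ be the space of sets of edges, with the measure under which each edge is kept independently with probability $r$.
For $\pi\in\Pi$, let $C(\pi)$ be the connected component of $1$, and put $h_g=1_{\{g\in C(\pi)\}}$.
These functions together form the indicator function of a subgroupoid of $\Pi\rtimes\Gamma$, which is positive definite.
We combine the corresponding multiplier with an expectation in each fiber.

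Let $\tilde M=L^\infty(\Pi\times Z)\rtimes\Gamma$.
Let $B\subset L^\infty(\Pi\times Z)$ consist of those $f$ for which $f(\pi,\cdot)$ is $\cF_{C(\pi)}$-measurable for almost every $\pi$.
If $f\in B$, then $(u_gfu_g^*)(\pi,\cdot)$ depends only on the labels of the component of $g$ in $\pi$.
This component is $C(\pi)$ whenever $h_g(\pi)=1$. Thus
\begin{equation*}
h_gu_gBu_g^*\subset B,\qquad (h_gu_g)(h_{g'}u_{g'})=h_gh_{gg'}u_{gg'},\qquad (h_gu_g)^*=h_{g^{-1}}u_{g^{-1}}.
\end{equation*}
It follows that the spaces $Bh_gu_g$ span a unital $*$-subalgebra of $\tilde M$. Let $N$ be its weak closure.
The expectation onto $N$ is the orthogonal projection, so it is given by $E_N(fu_g)=h_gE_B(f)u_g$,
where $E_B(f)(\pi,\cdot)=E_{C(\pi)}f(\pi,\cdot)$.

The map $\phi_r=E_M\circ E_N|_M$ is normal, unital, completely positive and trace preserving.
For $f\in L^\infty(Z)$ we have
\begin{equation*}
\phi_r(fu_g)=\Bigl(\int_\Pi h_g(\pi)E_{C(\pi)}f\,d\pi\Bigr)u_g=\sum_T r^{|T\cup[1,g]|}\,(Q_Tf)u_g .
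\end{equation*}
Hence $\phi_r$ converges strongly to the identity on $L^2(M)$ as $r\to1$.

Let $p\in L^\infty(Z)$ be the indicator function of finitely many level sets of $\ell_1$.
It commutes with every $E_T$, hence with every $Q_T$, and $pQ_T$ has finite rank by (iii).
For each $n$, only finitely many pairs $(T,g)$ satisfy $|T\cup[1,g]|\leq n$.
Therefore $a\mapsto p\phi_r(a)$ is compact on $L^2(M)$, and so is the completely positive map $a\mapsto p\phi_r(a)p$.
Letting $r\to1$ and $p\to1$ completes the proof.
\end{proof}

\subsection{The case of random skew products}\label{skew}
Let $U$ be a compact metrizable group with a decreasing sequence of open normal subgroups $U_m$ whose intersection is trivial.
Let $U$ act continuously on a second countable locally compact Hausdorff space $\Omega$, preserving a Borel probability measure.
Let $\alpha_j$, $j\in J$, be measure preserving homeomorphisms of $\Omega$.

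We equip $X=(U\times U)^{\Gamma\times J}$ with the Haar measure and the Bernoulli action of $\Gamma$.
For $x=(k_e,k'_e)_e\in X$ and an edge $e=(g,j)$, put
\begin{equation*}
\theta_e(x)=k_e\,\alpha_j\,k'_e .
\end{equation*}
A point $(x,\omega)\in X\times\Omega$ determines a family $(\omega_v)_{v\in\Gamma}$ in $\Omega$ by
$\omega_1=\omega$ and $\omega_{t(e)}=\theta_e(x)\omega_{o(e)}$.
Since each $\theta_e(x)$ preserves the measure, the pair $(x,\omega_v)$ has the product distribution for every $v$.
Shifting the whole configuration therefore gives a measure preserving action
\begin{equation*}
g(x,\omega)=(gx,\omega_{g^{-1}})=(gx,c(g,x)\omega)
\end{equation*}
of $\Gamma$ on $X\times\Omega$. Here $c$ is the cocycle determined by
\begin{equation}\label{cocycle}
c(s_j,x)=\theta_{(1,j)}(x)\in U\alpha_jU .
\end{equation}

\begin{prop}\label{general}
If every orbit of every $U_m$ is open in $\Omega$, then $L^\infty(X\times\Omega)\rtimes\Gamma$ has the Haagerup property.
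\end{prop}
\begin{proof}
For fixed $m$, consider the labels
\begin{equation*}
\ell_v=U_m\omega_v,\qquad \ell_e=(k_eU_m,k'_eU_m).
\end{equation*}
They take countably many values and generate a $\Gamma$-invariant $\sigma$-algebra.
As $m$ grows, these $\sigma$-algebras increase and separate points.
By Lemma \ref{perm} and Proposition \ref{countable}, it is enough to verify (ii) and (iii) of Definition \ref{markov} for each $m$.

Given $\ell_1$, the point $\omega_v$ lies in a compact set, obtained from the orbit $\ell_1$ by applying finitely many of the sets $U\alpha_j^{\pm1}U$.
A compact set meets only finitely many of the open orbits. The edge labels take finitely many values, so (iii) holds.

For (ii), let $\mathcal G$ be the $\sigma$-algebra generated by $\omega_1$ and the variables $k_e,k'_e$ with $e$ in $T$. It contains $\cF_T$.
The part of $T'$ outside $T$ is a union of branches, each attached by one edge $e$ to a vertex $v$ of $T\cap T'$.
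The labels of a branch are functions of $\omega_v$ and of the edge variables of that branch.
Thus the branches are conditionally independent given $\mathcal G$, and the conditional law of the labels of each branch depends only on $\omega_v$.

We claim that this law depends only on $U_m\omega_v$. Let $u\in U_m$.
If $v=o(e)$, then $\omega_v$ and $k'_e$ enter the labels only through $k'_e\omega_v$ and $k'_eU_m$.
Neither changes when $(\omega_v,k'_e)$ is replaced by $(u\omega_v,k'_eu^{-1})$, and this replacement preserves the law of $k'_e$.
If $v=t(e)$, argue in the same way with $k_e^{-1}\omega_v$ and $k_eU_m$, replacing $(\omega_v,k_e)$ by $(u\omega_v,uk_e)$ and using that $U_m$ is normal.
This proves the claim.

Consequently, for every bounded $\cF_{T'}$-measurable function $f$, its expectation onto $\mathcal G$ is $\cF_{T\cap T'}$-measurable.
Since $\cF_{T\cap T'}\subset\cF_T\subset\mathcal G$, we obtain $E_Tf=E_{T\cap T'}f$, which is (ii).
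\end{proof}

The next lemma is a version of Kakutani's random ergodic theorem (\cite{Ka}).

\begin{lem}\label{kakutani}
Every $\Gamma$-invariant $f\in L^2(X\times\Omega)$ is a function of $\omega$ alone and is invariant under all $\alpha_j$.
\end{lem}
\begin{proof}
Let $E_v$ be the expectation onto the $\sigma$-algebra generated by $\omega_v$. By invariance, $\|E_vf\|_2$ does not depend on $v$.
Let $f_n$ be the expectation of $f$ given $\omega_1$ and the edge variables in the ball of radius $n$ around $1$, and put $\varepsilon_n=\|f-f_n\|_2$.
Take $g$ of length $2n$, and let $v$ be the midpoint of $[1,g]$.
The functions $f_n$ and $f_n\circ g^{-1}$ depend only on $\omega_v$ and on two disjoint sets of edge variables.
Hence they are conditionally independent given $\omega_v$, and
\begin{equation*}
\|f\|_2^2-2\varepsilon_n\|f\|_2\leq|\langle f_n,f_n\circ g^{-1}\rangle|
=|\langle E_vf_n,E_v(f_n\circ g^{-1})\rangle|\leq(\|E_1f\|_2+\varepsilon_n)^2 .
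\end{equation*}
Since $\varepsilon_n\to0$, we get $f=E_1f$.
Invariance under $s_j$ now says that $f\circ(k\alpha_jk')=f$ for almost all $k,k'\in U$.
The representation of $U$ on $L^2(\Omega)$ is continuous, so this holds also for $k=k'=1$.
\end{proof}

\section{The Main Theorem}
\begin{thm}\label{main}
There are ergodic relations $\cR$ and $\cR'$ with the following properties:
\begin{itemize}
\item[{\rm (i)}] $L(\cR)\cong L(\cR')$, and this $\mathrm{II}_1$ factor has the Haagerup property.
\item[{\rm (ii)}] The relation $\cR'$ has the Haagerup property.
\item[{\rm (iii)}] The relation $\cR$ does not have the Haagerup property.
Moreover, it contains a subrelation $\cS$ with infinite classes such that
\begin{equation*}
\lim_n\ \sup_{\varphi\in[\cS]}\int\bigl(1-\re\psi_n(y,\varphi^{-1}y)\bigr)\,d\mu(y)=0
\end{equation*}
whenever $\psi_n$ are positive definite functions on $\cR$ converging to $1$ almost everywhere.
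\end{itemize}
\end{thm}

We first choose the data for Section \ref{skew}.
Let $K=(\F^2)^{\N}$, a compact abelian group. We write its elements as pairs $\chi=(\chi',\chi'')$ of sequences in $\F$.
The position of the first non-zero entry of a sequence is denoted by $\ord$, with $\ord 0=\infty$.
Put $K_m=\{\chi\in K\ |\ \ord\chi\geq m\}$.
The dual group of $K$ is $W=\bigoplus_{\N}\F^2$, with the pairing $\langle w,\chi\rangle=\sum_iw(i)\cdot\chi(i)\in\F$.
Automorphisms $\theta$ of $K$ act on $W$ so that $\langle\theta w,\theta\chi\rangle=\langle w,\chi\rangle$.

Let $U$ be the group of automorphisms of $K$ of the form
\begin{equation*}
(k\chi)(i)=\chi(i)+\sum_{l\leq i-3}k_{il}\,\chi(l),\qquad k_{il}\in M_2(\F).
\end{equation*}
It is compact for the product topology on the coefficients. Let $U_m$ be the kernel of its action on $K/K_m$.
Let $S$ be the shift on $\F^{\N}$, given by $(S\chi')(i)=\chi'(i+1)$. We take $J=\{\pm1,\pm2\}$ and, for $j=1,2$,
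\begin{equation*}
\alpha_j(\chi',\chi'')=(\chi'+S^j\chi'',\chi''),\qquad \alpha_{-j}(\chi',\chi'')=(\chi',\chi''+S^j\chi').
\end{equation*}
Section \ref{skew} provides the space $X$ and a cocycle $c$ with values in the automorphism group of $K$.
The group $\Gamma$ acts on $X\times K^n$ through the diagonal action of $c$.

The first lemma says that $U$ is large.

\begin{lem}\label{large}
For every $n\geq1$, the action of $\Gamma$ on $X\times K^n$ is ergodic, and $L^\infty(X\times K^n)\rtimes\Gamma$ has the Haagerup property.
\end{lem}
\begin{proof}
Let $\Omega\subset K^n$ be the set of linearly independent $n$-tuples over $\F$.
It is open, conull, and invariant under all automorphisms of $K$.
Let $(\chi_1,\dots,\chi_n)\in\Omega$. Choose $N$ such that the images of the $\chi_i$ in $K/K_N$ are linearly independent, and put $N'=\max(N+2,m)$.
Given $\eta_1,\dots,\eta_n\in K_{N'}$, there is a linear map $\lambda:K\to K_{N'}$ which vanishes on $K_N$ and sends $\chi_i$ to $\eta_i$.
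Then $1+\lambda$ belongs to $U_m$ and sends $\chi_i$ to $\chi_i+\eta_i$.
Thus the orbits of $U_m$ in $\Omega$ are open, and Proposition \ref{general} applies.

For ergodicity, identify $W$ with $\F[t]^2$.
The transposes of $\alpha_1$ and $\alpha_{-1}$ send $(w',w'')$ to $(w',w''+tw')$ and $(w'+tw'',w'')$, respectively.
If $(w',w'')\neq0$, one of them increases $\max(\deg w',\deg w'')$.
So the group they generate has only infinite orbits in $W^n\setminus\{0\}$.
Comparing Fourier coefficients, we see that a function in $L^2(K^n)$ invariant under $\alpha_{\pm1}$ is constant.
Now apply Lemma \ref{kakutani}.
\end{proof}

The second lemma says that $U$ is small enough to respect a paradoxical decomposition near $0$.
For $\chi\neq0$, put $\delta(\chi)=\ord\chi''-\ord\chi'$.
We define subsets of $K\setminus\{0\}$ by
\begin{equation*}
P_j=\{\delta=j\}\quad(j\in J),\qquad H_+=K_2\cap\{\delta\leq0\},\qquad H_-=K_2\cap\{\delta\geq0\}.
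\end{equation*}

\begin{lem}\label{small}
For $j=1,2$ and $x\in X$, we have $c(s_j,x)H_+\subset P_j$ and $c(s_{-j},x)H_-\subset P_{-j}$.
\end{lem}
\begin{proof}
An element of $U$ changes neither $\ord\chi$ nor the entries of $\chi$ at the positions $\ord\chi$, $\ord\chi+1$ and $\ord\chi+2$.
These data decide whether $\chi$ lies in $P_{\pm j}$ or $H_\pm$. Hence all these sets are $U$-invariant.
If $\chi\in H_+$, then $2\leq\ord\chi''<\infty$ and $\ord(S^j\chi'')=\ord\chi''-j<\ord\chi'$.
Therefore $\delta(\alpha_j\chi)=j$. By symmetry $\alpha_{-j}H_-\subset P_{-j}$, and the lemma follows from \eqref{cocycle}.
\end{proof}

Next, we define the two relations.
Put $K^\infty=\prod_{i\geq1}K$ and $D=\bigoplus_{i\geq1}\F$, with dual group $\hat D=\prod_{i\geq1}\F$.
The group $\Gamma$ acts on
\begin{equation*}
Z=X\times K^\infty\times K\quad\mbox{and}\quad Y=X\times K^\infty\times\hat D
\end{equation*}
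by $c$ on every copy of $K$, and trivially on $\hat D$.
We let $D$ act on $Z$ and $W$ act on $Y$ by
\begin{align*}
d\,(x,(\chi_i),\chi)&=\Bigl(x,(\chi_i),\chi+\sum_id_i\chi_i\Bigr),\\
w\,(x,(\chi_i),\eta)&=\bigl(x,(\chi_i),\eta+(\langle w,\chi_i\rangle)_i\bigr).
\end{align*}
Almost surely, the $\chi_i$ are linearly independent and separate the points of $W$. So both actions are essentially free.
The action of $D$ commutes with $\Gamma$, while
\begin{equation}\label{comm}
g(wy)=(c(g,x)w)(gy)
\end{equation}
for every $y\in Y$ with first coordinate $x$.

Let $\cR'$ be the orbit relation of $D\times\Gamma$ on $Z$.
Let $\cR$ be the relation on $Y$ generated by $W$ and $\Gamma$, and let $\cS$ be the orbit relation of $W$.
Since $\Gamma$ acts essentially freely on $X$, the action of $D\times\Gamma$ is essentially free.
For the same reason and by \eqref{comm}, almost every element of $\cR$ is uniquely of the form $(wgy,y)$.

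For $w\in W$, let $a_w$ be the function $(-1)^{\langle w,\chi\rangle}$ on $X\times K$, which we also view on $Z$.
Put $X(g,w,w')=\{gx\ |\ c(g,x)w=w'\}$. For fixed $g$ and $w$, only finitely many of these sets are non-empty, since $U$ has finite orbits in $W$.
We have
\begin{equation}\label{dual}
a_w\circ g^{-1}=\sum_{w'}1_{X(g,w,w')}\,a_{w'} .
\end{equation}

\begin{lem}\label{fourier}
The algebras $L(\cR')$ and $L(\cR)$ are isomorphic.
\end{lem}
\begin{proof}
The algebra $L(\cR')=L^\infty(Z)\rtimes(D\times\Gamma)$ is generated by $A_0=L^\infty(X\times K^\infty)$
and the three unitary representations $a_w$, $u_d$, $u_g$.
The $a_w$ and $u_d$ commute with $A_0$. The $u_g$ implement the action on $A_0$ and commute with the $u_d$.
The remaining relations are \eqref{dual} and
\begin{equation*}
u_da_w=(-1)^{\sum_id_i\langle w,\chi_i\rangle}\,a_wu_d .
\end{equation*}
Thus the elements $fa_wu_du_g$ with $f\in A_0$ span a dense $*$-subalgebra.
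The trace of such an element is $\int f$ if $w$, $d$ and $g$ are all trivial, and $0$ otherwise.

The algebra $L(\cR)$ is generated by $A_0$, the unitaries $u_w$ and $u_g$, and the characters $e_d=(-1)^{\sum_i d_i\eta_i}$ of $\hat D$.
By \eqref{comm} and the definition of the action of $W$,
they satisfy the same relations, with $u_w$ in place of $a_w$ and $e_d$ in place of $u_d$.
The trace of $fu_we_du_g$ is given by the same formula.
Hence $fa_wu_du_g\mapsto fu_we_du_g$ defines a trace preserving isomorphism between dense $*$-subalgebras, and it extends to the weak closures.
\end{proof}

\begin{lem}\label{rigid}
Let $\pi$ and $\xi$ be associated with a positive definite function on $\cR$.
Let $W_2\subset W$ be the annihilator of $K_2$, and let $\varepsilon$ be the maximum of $\|\pi(\varphi)\xi-\xi\|$
over the finite set $W_2\cup\{s_j\ |\ j\in J\}$. Then
\begin{equation*}
\|\pi(\varphi)\xi-\xi\|^2\leq48\,\varepsilon\qquad\mbox{for all }\varphi\in[\cS].
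\end{equation*}
\end{lem}
\begin{proof}
The action of $W$ fixes the coordinate $x$, so $\pi(W)$ commutes with $L^\infty(X)$.
Let $\sP$ be their joint spectral measure on $X\times K$.
It satisfies $\sP(B\times K)=1_B$ for $B\subset X$ and $\pi(w)=\int a_w\,d\sP$.
By \eqref{comm},
\begin{equation*}
\pi(g)\pi(w)\pi(g)^*=\sum_{w'}1_{X(g,w,w')}\,\pi(w').
\end{equation*}
Comparing with \eqref{dual}, we get $\pi(g)\sP(B)\pi(g)^*=\sP(gB)$ for every Borel set $B\subset X\times K$.

Define a probability measure on $K$ by $\nu(B)=\|\sP(X\times B)\xi\|^2$.
The projection $\sP(X\times K_2)$ is the average of $\pi(w)$ over $W_2$. Hence $\nu(K\setminus K_2)\leq\varepsilon^2$.
For $j=1,2$, Lemma \ref{small} gives
\begin{equation*}
\nu(P_{\pm j})\geq\|\sP(X\times H_\pm)\,\pi(s_{\pm j})^*\xi\|^2\geq\nu(H_\pm)-2\varepsilon .
\end{equation*}
The four sets $P_{\pm j}$ are disjoint subsets of $K\setminus\{0\}$, and $H_+\cup H_-=K_2\setminus\{0\}$.
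Adding the four inequalities, we obtain
\begin{equation*}
\nu(K\setminus\{0\})\geq2\bigl(\nu(K\setminus\{0\})-\varepsilon^2\bigr)-8\varepsilon .
\end{equation*}
Since $\varepsilon\leq2$, it follows that $\nu(K\setminus\{0\})\leq12\varepsilon$.

The vector $\xi_0=\sP(X\times\{0\})\xi$ is fixed by $\pi(W)$.
It is then fixed by $\pi([\cS])$, because every element of $[\cS]$ agrees piecewise with elements of $W$.
As $\|\xi-\xi_0\|^2\leq12\varepsilon$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{large}, the action of $\Gamma$ on $Z$ is ergodic, being an inverse limit of ergodic actions.
So $L(\cR')$ is a $\mathrm{II}_1$ factor. By Lemma \ref{fourier}, $L(\cR)$ is the same factor, and $\cR$ is ergodic.

Keeping only the coordinates $x,\chi_1,\dots,\chi_n,\chi$ and the first $n$ summands of $D$, we obtain subalgebras
\begin{equation*}
\bigl(L^\infty(X\times K^{n+1})\rtimes\Gamma\bigr)\rtimes\F^n\subset L(\cR').
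\end{equation*}
They increase with $n$ and have dense union. Lemmas \ref{large} and \ref{perm} now give (i).

The group $D\times\Gamma$ has the Haagerup property.
If $h_n$ are normalized positive definite functions on it which vanish at infinity and converge to $1$,
then the functions $(\gamma z,z)\mapsto h_n(\gamma)$ prove (ii).

Finally, let $\psi_n$ be positive definite functions on $\cR$ converging to $1$ almost everywhere.
By \eqref{gns} and dominated convergence, the corresponding numbers $\varepsilon$ in Lemma \ref{rigid} tend to $0$.
This gives the limit formula in (iii).
In particular, if $n$ is large, then for every $w\in W$ the set of $y$ with $\re\psi_n(y,wy)>1/2$ has measure at least $1/2$.
The graphs of the elements of $W$ are disjoint, so $\mu_{\cR}(\{|\psi_n|>1/2\})=\infty$.
Therefore $\cR$ does not have the Haagerup property.
\end{proof}

\begin{rmk}
By Theorem \ref{classical} (iii), the relation $\cR$ is not generated by an essentially free action of any countable group.
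The random automorphisms cannot be omitted.
With $U$ trivial, the same construction yields a free action of $W\rtimes\Gamma$,
and the proof of Lemma \ref{rigid} shows that this group does not have the Haagerup property.
\end{rmk}

\section{Examples and Applications}

\subsection{Line Bundles}
Twists are the measurable counterparts of Fell line bundles.
Takeishi (\cite[Section 5.2]{T}) suggested that the algebras of the line bundles over a fixed groupoid should have many properties in common besides nuclearity.
In the measurable setting, the Haagerup property is not one of them. This is much easier to see than Theorem \ref{main}.

\begin{prop}
There are an ergodic relation $\cR$ and a $2$-cocycle $\sigma$ such that $L(\cR,\sigma)$ has the Haagerup property and $L(\cR)$ does not.
\end{prop}
\begin{proof}
Put $H=SL_2(\Z)$ and $\Lambda=\Z^2\rtimes H$.
The surjection of $H$-modules $\Z[H]\to\Z^2$, $h\mapsto h(1,0)$, induces a surjection of the wreath product $\tilde\Lambda=\Z[H]\rtimes H$ onto $\Lambda$.
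Its kernel $A$ is abelian.
The group $\tilde\Lambda$ has the Haagerup property by \cite{CSV}, whereas $\Lambda$ does not, since $\Z^2\subset\Lambda$ has relative property (T).

Let $X_1$ be the profinite completion of $\Lambda$, and put $M=L^\infty(X_1)\rtimes\tilde\Lambda$.
Compose the multipliers of positive definite functions on $\tilde\Lambda$ vanishing at infinity
with the equivariant expectations onto the finite quotients of $X_1$.
The resulting maps show that $M$ has the Haagerup property.

Since $A$ acts trivially on $X_1$, the algebra $M$ is a twisted crossed product of $L^\infty(X_1)\bar\otimes L(A)=L^\infty(X_1\times\hat A)$ by $\Lambda$.
The action on $X_1\times\hat A$ is free because $\Lambda$ is residually finite.
It is ergodic because the action on $X_1$ is ergodic and the action on $\hat A$ is weakly mixing, all orbits in $A\setminus\{0\}$ being infinite.
Thus $M=L(\cR,\sigma)$ for its orbit relation $\cR$. On the other hand, $L(\cR)$ contains $L(\Lambda)$.
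\end{proof}

\subsection{Compactness on $L^1$}
The following theorem locates the obstruction in Theorem \ref{main}.
Its proof adapts the second half of Takeishi's argument.
In place of the fiberwise norm of a vector, we take the positive vector in a standard form which defines the same state.
We use the following facts from \cite{H}.
Every normal positive functional $f$ on a von Neumann algebra is implemented by a unique vector $\zeta_f$ in the positive cone of the standard form,
one has $\|\zeta_f-\zeta_{f'}\|^2\leq\|f-f'\|$,
and every automorphism is implemented by a unique unitary preserving the cone.

\begin{thm}\label{positive}
Let $\cR$ be a relation on $(Y,\mu)$ and $M=L(\cR,\sigma)$.
Suppose that there are normal, unital, trace preserving, completely positive maps $\phi_n:M\to M$
which are compact on $L^1(M)$ and satisfy $\|\phi_n(a)-a\|_2\to0$ for all $a\in M$.
Then $\cR$ has the Haagerup property.
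\end{thm}
\begin{proof}
Fix one of the maps, $\phi$.
Let $\cH$ be the associated $M$-$M$-bimodule, with a vector $\xi$ such that $\langle a\xi b,\xi\rangle=\tau(\phi(a)b)$.
Let $\cQ\subset B(\cH)$ be the commutant of the left action of $L^\infty(Y)$ and the right action of $M$; it need not be tracial.
Then $L^\infty(Y)$ lies in the center of $\cQ$.
Conjugation by $u_\varphi$ defines an action of $[\cR]$ on $\cQ$, the twist having no effect on it.
Let $\pi$ be its canonical implementation on the standard form of $\cQ$,
and let $\zeta$ be the vector in the positive cone which defines the same state on $\cQ$ as $\xi$.

This state restricts to $\mu$ on $L^\infty(Y)$.
By uniqueness of the implementation, $1_B\pi(\varphi)$ depends only on the restriction of $\varphi^{-1}$ to $B$.
Hence there is a function $\psi:\cR\to[0,1]$ with
\begin{equation*}
\langle f\pi(\varphi)\zeta,\zeta\rangle=\int_Yf(y)\,\psi(y,\varphi^{-1}y)\,d\mu(y)\qquad(f\in L^\infty(Y),\ \varphi\in[\cR]).
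\end{equation*}
Expanding $\|\sum_if_i\pi(\varphi_i)\zeta\|^2$ shows that $\psi$ is positive definite.
The vectors $\pi(\varphi)\zeta$ and $\zeta$ define the same states on $\cQ$ as $u_\varphi\xi$ and $\xi u_\varphi$, respectively. Therefore
\begin{equation*}
2\int_Y\bigl(1-\psi(y,\varphi^{-1}y)\bigr)\,d\mu(y)=\|\pi(\varphi)\zeta-\zeta\|^2\leq2\|u_\varphi\xi-\xi u_\varphi\| .
\end{equation*}
Since $\|u_\varphi\xi-\xi u_\varphi\|^2=2-2\re\tau(\phi(u_\varphi)u_\varphi^*)$,
the functions obtained from the $\phi_n$ converge to $1$ almost everywhere along a subsequence.
It remains to prove that $\mu_{\cR}(\{\psi>\varepsilon\})<\infty$ for every $\varepsilon>0$.

Call a set $B=\{(y,\varphi^{-1}y)\ |\ y\in F\}$ with $\varphi\in[\cR]$ and $F\subset Y$ a {\it bisection}, and put $v_B=1_Fu_\varphi$.
Then $\|v_B\|_1=\|v_B\|_2^2=\mu_{\cR}(B)$. We claim that
\begin{equation}\label{variation}
\int_B\psi\,d\mu_{\cR}\leq\sup\sum_i\|\phi(v_{B_i})\|_1,
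\end{equation}
where the supremum is over finite partitions $(B_i)$ of $B$.
This is a case of Uhlmann's bound for transition probabilities (\cite{Uh}), and we include the argument.
There are $\cQ$-linear partial isometries $V_1,V_2$ from the standard form to $\cH$, with initial spaces the cyclic subspaces of
$1_F\pi(\varphi)\zeta$ and $1_F\zeta$, which send these vectors to $1_Fu_\varphi\xi$ and $1_F\xi$.
The left side of \eqref{variation} equals $\langle V1_Fu_\varphi\xi,1_F\xi\rangle$ for the contraction $V=V_2V_1^*\in\cQ'$.
By Kaplansky's density theorem, $V$ is a weak limit of operators $\eta\mapsto\sum_i1_{F_i}\eta\, b_i$,
where $(F_i)$ is a finite partition of $Y$ and $b_i\in M$ are contractions.
For such an operator the inner product is $\sum_i\tau(\phi(1_{F\cap F_i}u_\varphi)b_i)$. This proves \eqref{variation}.

Suppose now that $\{\psi>\varepsilon\}$ has infinite measure, and split it into countably many bisections of positive measure.
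By \eqref{variation}, each of them, say $B$, has a finite partition with $\sum_i\|\phi(v_{B_i})\|_1\geq\frac34\varepsilon\mu_{\cR}(B)$.
Since $\|\phi(v_{B_i})\|_1\leq\mu_{\cR}(B_i)$, the parts satisfying $\|\phi(v_{B_i})\|_1\geq\frac12\varepsilon\mu_{\cR}(B_i)$
have total measure at least $\frac14\varepsilon\mu_{\cR}(B)$.
We thus obtain disjoint bisections $B_i$ of infinite total measure such that the elements
\begin{equation*}
z_i=\phi(v_{B_i})/\mu_{\cR}(B_i)\in L^1(M)
\end{equation*}
have norm at least $\varepsilon/2$.
They lie in a compact set. Passing to a subfamily which still has infinite total measure,
we may assume that $\|z_i-z_{i'}\|_1\leq\varepsilon/4$ for all $i,i'$.
The $v_{B_i}$ are orthogonal in $L^2(M)$, so any finite subfamily of total measure $t$ satisfies
\begin{equation*}
\frac{\varepsilon t}{4}\leq\Bigl\|\phi\Bigl(\sum_iv_{B_i}\Bigr)\Bigr\|_1\leq\Bigl\|\sum_iv_{B_i}\Bigr\|_2=\sqrt t .
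\end{equation*}
This is impossible for large $t$.
\end{proof}

It follows that the factor of Theorem \ref{main} has the Haagerup property but admits no approximation of the identity as in Theorem \ref{positive}.
So compactness on $L^2$ and compactness on $L^1$ lead to different approximation properties for $\mathrm{II}_1$ factors.

\begin{rmk}
Our relation has a subrelation with relative property (T), but it does not have property (T) itself.
We do not know whether an ergodic relation with property (T) and infinite classes can have a von Neumann algebra with the Haagerup property.
We also leave open whether the weak$^*$ completely bounded approximation property of $L(\cR)$ implies weak amenability of $\cR$.
\end{rmk}

\begin{thebibliography}{10}

\bibitem{AD}
C.~Anantharaman-Delaroche, \emph{The Haagerup property for discrete measured groupoids},
Operator algebra and dynamics, Springer Proc. Math. Stat., vol.~58, Springer, 2013, pp.~1--30.

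\bibitem{Bu}
M.~Burger, \emph{Kazhdan constants for $SL(3,\Z)$}, J. Reine Angew. Math. \textbf{413} (1991), 36--67.

\bibitem{Ch}
M.~Choda, \emph{Group factors of the Haagerup type}, Proc. Japan Acad. Ser. A Math. Sci. \textbf{59} (1983), 174--177.

\bibitem{CFW}
A.~Connes, J.~Feldman, and B.~Weiss, \emph{An amenable equivalence relation is generated by a single transformation},
Ergodic Theory Dynam. Systems \textbf{1} (1981), 431--450.

\bibitem{CSV}
Y.~Cornulier, Y.~Stalder, and A.~Valette, \emph{Proper actions of wreath products and generalizations},
Trans. Amer. Math. Soc. \textbf{364} (2012), 3159--3184.

\bibitem{FM}
J.~Feldman and C.~C. Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras. II},
Trans. Amer. Math. Soc. \textbf{234} (1977), 325--359.

\bibitem{H}
U.~Haagerup, \emph{The standard form of von Neumann algebras}, Math. Scand. \textbf{37} (1975), 271--283.

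\bibitem{J1}
P.~Jolissaint, \emph{Haagerup approximation property for finite von Neumann algebras}, J. Operator Theory \textbf{48} (2002), 549--571.

\bibitem{J2}
P.~Jolissaint, \emph{The Haagerup property for measure-preserving standard equivalence relations},
Ergodic Theory Dynam. Systems \textbf{25} (2005), 161--174.

\bibitem{Ka}
S.~Kakutani, \emph{Random ergodic theorems and Markoff processes with a stable distribution},
Proceedings of the Second Berkeley Symposium on Mathematical Statistics and Probability, University of California Press, 1951, pp.~247--261.

\bibitem{OP}
N.~Ozawa and S.~Popa, \emph{On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra, II},
Amer. J. Math. \textbf{132} (2010), 841--866.

\bibitem{Po}
S.~Popa, \emph{On a class of type $\mathrm{II}_1$ factors with Betti numbers invariants}, Ann. of Math. (2) \textbf{163} (2006), 809--899.

\bibitem{Sh}
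Y.~Shalom, \emph{Bounded generation and Kazhdan's property (T)}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{90} (1999), 145--168.

\bibitem{T}
T.~Takeishi, \emph{On nuclearity of $C^*$-algebras of Fell bundles over \'etale groupoids}, Publ. Res. Inst. Math. Sci. \textbf{50} (2014), 251--268.
Numbering as in the arXiv version of January 2013.

\bibitem{U}
Y.~Ueda, \emph{Notes on treeability and costs for discrete groupoids in operator algebra framework},
Operator Algebras: The Abel Symposium 2004, Springer, 2006, pp.~259--279.

\bibitem{Uh}
A.~Uhlmann, \emph{The ``transition probability'' in the state space of a $*$-algebra}, Rep. Math. Phys. \textbf{9} (1976), 273--279.

\end{thebibliography}

\end{document}
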